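\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Ancient ovals for the Allen--Cahn equation]{Classification of ancient ovals for the Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact ancient noncollapsed mean curvature flow in $\R^{n+1}$ is realized by an entire solution of the parabolic Allen--Cahn equation, which is unique up to time translation. Conversely, every time-monotone entire solution whose interfaces are compact, noncollapsed, asymptotically cylindrical and shrink at an almost parabolic rate arises in this way. Consequently, for each cylinder $\R^k\times S^{n-k}$ these solutions form a $k$-parameter family, modulo rigid motions and time translations.
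\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The parabolic Allen--Cahn equation
\begin{equation}\label{AC}
\cS[u]:=\partial_tu-\Delta u-f(u)=0,\qquad f(u)=u-u^3,
\end{equation}
is the basic diffuse model of mean curvature flow. Its entire solutions, those defined on all of $\R^{n+1}\times\R$, are the counterparts of ancient flows. Throughout, $n\geq1$, and a \emph{solution} is a smooth entire solution of \eqref{AC} with values in $(-1,1)$.

\subsection{The correspondence problem}
At large scales a transition layer looks like $g(d)$, where $g(s)=\tanh(s/\sqrt2)$ and $d$ is the signed distance to a hypersurface moving by mean curvature \cite{dMS,ESS,Ilm}. These convergence results concern bounded intervals of rescaled time. They do not say which ancient flows are realized by entire solutions, or in how many ways.

For compact interfaces there are two earlier constructions. Del Pino and Gkikas \cite{dPG} found radial solutions with one or several shrinking spherical layers. Taniguchi \cite{Tan} obtained radial and nonradial entire solutions as limits of traveling fronts, and conjectured that the nonradial ones are associated with the ancient ovals of mean curvature flow. To our knowledge, no solution with the asymptotics of a nonround noncollapsed oval has been constructed, and no uniqueness theorem is available. In this paper we solve the correspondence problem for all compact noncollapsed flows.

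\subsection{Ancient ovals}
A mean convex flow is \emph{noncollapsed} if every point has interior and exterior tangent balls of radius $\alpha/H$, for a fixed $\alpha>0$. Nonround compact ancient examples were constructed in \cite{Whi,HH,DH}. They were classified by Angenent, Daskalopoulos and Sesum in the two-convex case \cite{ADS}, by B.~Choi, Daskalopoulos, Du, Haslhofer and Sesum in the bubble-sheet case in $\R^4$ \cite{CDDHS}, and by Bamler and Lai in general \cite{BL}; see also \cite{CDZ}. We use the following facts. We write $x=(x',x'')\in\R^k\times\R^{m+1}$, where $m=n-k$.

\begin{theorem}[ancient ovals]\label{known}
Let $M=\{M_t\}$ be a compact ancient noncollapsed mean curvature flow in $\R^{n+1}$.
\begin{enumerate}[(a)]
\item \cite{HK,Ham,CM} $M_t$ is convex, $|\nabla^jA|\leq C_jH^{j+1}$, and $H$ is nondecreasing in time at each fixed normal direction. For some $0\leq k<n$, in suitable orthogonal coordinates, $\lambda M_{\lambda^{-2}t}\to\R^k\times S^m(\sqrt{2m|t|})$ as $\lambda\to0$. If $k=0$, the flow is a round sphere.
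\item \cite{DZ,BL} If $k\geq1$, then over compact subsets of the cylinder $|t|^{-1/2}M_t$ is a graph with radius
\[
\sqrt{2m}\Big(1-\frac{|x'|^2-2k}{4\log|t|}\Big)+o\Big(\frac1{\log|t|}\Big)\quad\text{in }C^2 .
\]
\item \cite[Theorems 1.2--1.4]{BL} Modulo space-time translations, the flows with a given cylinder are parametrized $\mathrm O(k)$-equivariantly by the positive definite $k\times k$ matrices $Q$. Suitably centered, the flow is invariant under $\mathrm O(m+1)$ and under the reflections in the eigendirections of $Q$.
\end{enumerate}
\end{theorem}

To carry these notions over to \eqref{AC} we use arrival times.

\begin{definition}[oval type]\label{def_type}
A function $T\in C^2(\R^{n+1})$ is of \emph{oval type} if:
\begin{enumerate}[(O1)]
\item $\nabla^2T$ is bounded;
\item for some $0\leq k<n$, in suitable orthogonal coordinates, $R^{-2}T(Rx)\to-|x''|^2/(2m)$ locally uniformly as $R\to\infty$;
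\item $T(x)\to-\infty$ as $|x|\to\infty$, and for every $\kappa>0$ we have $|\nabla T|\geq|T|^{1/2-\kappa}$ outside a compact set.
\end{enumerate}
\end{definition}

In terms of the level sets $\{T=t\}$, condition (O1) expresses noncollapsing and (O2) prescribes the tangent flow at $-\infty$. Condition (O3) says that the level sets are compact and move with speed at most $|t|^{-1/2+o(1)}$. The arrival time of every compact ancient noncollapsed flow has these properties near infinity, see Lemma \ref{lem_type}.

\begin{definition}[Allen--Cahn oval]\label{def_oval}
An \emph{Allen--Cahn oval} is a solution $u$ with $\partial_tu<0$ for which there is a function $T_u$ of oval type such that $u(x,t)$ has the sign of $T_u(x)-t$ for all $x$ and all $t\ll0$.
\end{definition}

We assume no symmetry, no convexity and no rate of convergence in (O2). The spherical case $k=0$ is included.

\subsection{Main results and consequences}
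Let $d_M(\cdot,t)$ be the signed distance to $M_t$, positive inside. We call a solution $u$ \emph{asymptotic} to $M$ if for some $\theta>0$
\begin{equation}\label{asym}
\sup_x\big|u(x,t)-g(d_M(x,t))\big|=O(|t|^{-\theta/2})\qquad\text{as }t\to-\infty.
\end{equation}
The first theorem makes no further assumption on $u$.

\begin{theorem}[existence and uniqueness]\label{thm_eu}
Let $M$ be a compact ancient noncollapsed mean curvature flow in $\R^{n+1}$. Up to time translation, there is exactly one solution $u$ asymptotic to $M$. It is an Allen--Cahn oval, and \eqref{asym} holds for every $\theta<1$.
\end{theorem}

\begin{theorem}[classification of Allen--Cahn ovals]\label{thm_class}
Every Allen--Cahn oval is asymptotic to a compact ancient noncollapsed mean curvature flow, which is unique up to time translation. Hence, modulo time translations, Allen--Cahn ovals correspond bijectively to such flows.
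\end{theorem}

Together with Theorem \ref{known} (ancient ovals) this gives an explicit list.

\begin{corollary}[moduli space]\label{cor_moduli}
Modulo rigid motions and time translations, the Allen--Cahn ovals with cylinder $\R^k\times S^{n-k}$ are in bijection with $\{0<q_1\leq\dots\leq q_k\}$. For $k=0$ there is exactly one.
\end{corollary}

For example, in $\R^4$ there is one radial solution, a one-parameter family of neck ovals, and a two-parameter family of bubble-sheet ovals.

\begin{corollary}[shape]\label{cor_shape}
After a rigid motion, every Allen--Cahn oval is $\mathbb Z_2^k\times\mathrm O(n+1-k)$-symmetric. Its nodal sets are strictly convex for $t\ll0$.
\end{corollary}

Let us be precise about the scope. Conditions (O1)--(O3) are hypotheses of Theorem \ref{thm_class}, and we do not derive them from an energy bound. Collapsed solutions, solutions with several layers and traveling fronts \cite{CGHNR,dPKW} are not classified here. Nor do we decide whether the particular solutions of \cite{Tan} satisfy Definition \ref{def_oval}.

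\subsection{Related prior work}
Our argument resembles that of \cite{CDDHS}, which builds on \cite{ADS}. There, the linearization at the cylinder has more nondecaying modes than the equation has symmetries. The authors first prove a spectral uniqueness theorem, by estimating the difference of two solutions separately in a cylindrical region and a tip region. They then remove some modes by symmetries, and match the remaining one with a member of a known family. We borrow the split into these two regions, with different proofs of the estimates.

Several tools are adapted from elsewhere. The approximate solution in Section \ref{sec_law} is the classical inner expansion \cite{dMS,dPKW}. Extracting the interface equation by projecting onto $g'$ is the method of Wang and Wei \cite{WW}; see \cite{NW} for the parabolic case. The barriers in Section \ref{sec_class} have the form introduced by Fife and McLeod \cite{FM}. Combining a blowdown argument with an estimate that prevents concentration near the axis is familiar from minimal surfaces, see e.g.\ \cite{ES}.

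\subsection{New difficulties}
Equation \eqref{AC} has no scaling symmetry, so all $k$ bending parameters have to be matched. There is also no known family of solutions to match them with. We therefore match with solutions of a different equation, the mean curvature flow itself.

The discrepancy between the two equations does not fade as $t\to-\infty$. We will see that the interface moves with speed
\begin{equation}\label{law_intro}
V=H+c_*\tr A^3+O(|t|^{-2+\kappa}),\qquad c_*=\frac{\int s^2g'(s)^2\,ds}{\int g'(s)^2\,ds}.
\end{equation}
The cubic term resonates with time translation. For the radial solution, integrating \eqref{law_intro} gives $T_u=-\frac{|x|^2}{2n}+\frac{c_*}n\log|x|+\mathrm{const}+o(1)$. So no fixed time shift of the flow serves as a barrier.

Finally, we need a tip estimate for interfaces that are not known to be symmetric or convex, and that solve the flow only approximately. The quadratic almost concavity estimate of \cite{CDDHS} is not available for them. We use instead that the reciprocal of the speed is a strict subsolution of the equation satisfied by time shifts.

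\subsection{Outline and conventions}
In Section \ref{sec_law}, we prove \eqref{law_intro} together with derivative estimates. In Section \ref{sec_spec}, we prove spectral uniqueness: if the arrival times of two interfaces differ by $O(|x|^\beta)$ with $\beta<1$, then their difference tends to a constant. Spatial translations show that this range of $\beta$ is sharp. In Section \ref{sec_class}, we pass from flows to solutions and back.

All estimates concern $t\ll0$. We put
\[
\e=|t|^{-1/2},\qquad \ell=\log^2|t|.
\]
We write $F=O^*(\e^a)$ if $|F|\leq C_\kappa\e^{a-\kappa}$ for every $\kappa>0$, uniformly in space. We write $O(\e^\infty)$ for terms smaller than every power of $\e$. A function is \emph{tame} if each of its space-time derivatives is $O^*(1)$. By interpolation on unit balls, \emph{a tame function that is $O^*(\e^a)$, pointwise or in $L^2$ on unit balls, has all derivatives $O^*(\e^a)$}. We use this without further comment. Solutions of \eqref{AC} are tame.

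The symbol $\partial^j$ denotes derivatives of parabolic order $j$, with $\partial_t$ counting twice. The symbol $\|\cdot\|_s$ denotes the local parabolic $C^s$ norm with $\e^{-1}$ as the unit of length. It is computed on backward parabolic balls of radius $\e^{-1+o(1)}$, and the precise radius does not affect $O^*$ statements.

For a family $N=\{N_t\}$ of closed hypersurfaces, $\nn$ is the inward normal, $V$ the inward speed and $d$ the signed distance, positive inside. The second fundamental form $A$ is positive on spheres. For functions on $N$, $\partial_t$ is the normal time derivative. The nodal sets of $u$ are denoted by $\Gamma=\{\Gamma_t\}$.

\section{The law of motion}\label{sec_law}

In this section, we reduce \eqref{AC} to an equation for the nodal sets.

\subsection{Slow families}

\begin{definition}[slow]
Let $0<p\leq1$. A smooth family $N$ of closed connected embedded hypersurfaces is \emph{slow of order $p$} if $A,V=O^*(\e^p)$ and the following holds. For every $\kappa>0$ and $t\ll0$, each point of $N_t$ has a parabolic neighborhood of radius $\e^{\kappa-1}$ in which $N$ is the graph of a single function $h$ with $|\nabla h|\leq1$. We call such $h$ a \emph{local graph}.
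\end{definition}

\begin{lemma}[oval type]\label{lem_type}
The level sets $N_t=\{T=t\}$ of a smooth function of oval type are slow of order $1$. They satisfy
\begin{equation}\label{bdgeo}
|A|\leq CV,\qquad|\nabla V|\leq CV^2,\qquad|\partial_tV|\leq CV^3 .
\end{equation}
Moreover, $\rho:=1/V=|\nabla T|$ and $R(t):=\max_{N_t}|x|$ are $O^*(\e^{-1})$. The arrival time of a compact ancient noncollapsed flow agrees with a function of oval type outside a compact set.
\end{lemma}

\begin{proof}
We have
\[
A=-V\,\nabla^2T|_{TN},\qquad\nabla V=-V^2\,\nabla^2T(\nn,\cdot)|_{TN},\qquad\partial_tV=-V^3\,\nabla^2T(\nn,\nn).
\]
So (O1) is equivalent to \eqref{bdgeo} near infinity. On $B(x,c\rho(x))$ the vector $\nabla T$ varies by at most $\rho(x)/10$, so the level sets are graphs there. By (O3), $V=O^*(\e)$. Integrating this gives the bound for $R(t)$, and (O1) then gives the bound for $\rho$. Since $\{T\leq t\}\cong N_t\times(-\infty,t]$ and $\R^{n+1}$ has one end, $N_t$ is connected.

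For a flow, Theorem \ref{known}(a) gives \eqref{bdgeo} and (O2). Part (b) and convexity give $R(t)=O(|t|^{1/2}\log|t|)$. If the flow becomes extinct at the origin at time $0$, the monotonicity of $H$ gives $|t|H\leq R(t)$. This is (O3).
\end{proof}

For a slow family, $d$ is smooth on $\{|d|\leq3\ell\}$. We extend functions from $N$ to this tube as constants along normals. Since $\Delta d=-\sum_i\lambda_i/(1-\lambda_id)$, where the $\lambda_i$ are the principal curvatures, we have
\begin{equation}\label{heat_d}
(\partial_t-\Delta)d=H-V+|A|^2d+\tr A^3\,d^2+O^*(\e^{4p}).
\end{equation}
All functions of $d$ below converge exponentially as $d\to\pm\infty$. We tacitly interpolate them to their limits on $\{\ell\leq|d|\leq2\ell\}$, which produces only errors $O(\e^\infty)$. Finally, put $L=-\partial_s^2-f'(g)$. This operator on $L^2(\R)$ is nonnegative, its kernel is spanned by $g'$, and it has a spectral gap $\mu>0$.

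\begin{lemma}[one-sided maximum principle]\label{lem_mp}
Let $N$ be slow, and let $\omega$ be a bounded function with $\sup_x|\omega-f'(g(d))|\to0$ as $t\to-\infty$. Suppose that $w$ is bounded and smooth, and that for $t\ll0$
\[
w\leq0\ \text{ on }N,\qquad(\partial_t-\Delta-\omega)w\leq K\e^a\ \text{ off }N,
\]
where $K,a\geq0$. Then $w\leq CK\e^a$ for $t\ll0$.
\end{lemma}

\begin{proof}
On $[0,\infty)$ consider
\[
\zeta(s)=g'(s)\Big(\frac1{g'(0)}+\int_0^s\frac{1-g}{(g')^2}\Big).
\]
This function is positive, solves $L\zeta=1$, and tends to $1/2$ exponentially. By \eqref{heat_d}, $(\partial_t-\Delta-\omega)\zeta(|d|)\geq\frac12$ off $N$ for $t\ll0$. Fix $\gamma>0$ with $\gamma\sup\zeta\leq\frac12$. For every $\delta>0$, the function $(2K\e^a+\delta e^{-\gamma t})\zeta(|d|)$ is a supersolution off $N$. It exceeds $w$ on $N$, and everywhere at very negative times. Apply the maximum principle and let $\delta\to0$.
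\end{proof}

\subsection{Approximate solutions}
Let $P_2(s)=-s$ and $P_3(s)=c_*-s^2$. Since $\int P_i(g')^2=0$, the functions
\[
g_i(s)=g'(s)\int_0^s g'(\sigma)^{-2}\int_\sigma^\infty P_i\,(g')^2\;d\sigma
\]
satisfy $Lg_i=P_i\,g'$, $g_i(0)=0$ and $|g_i|+|g_i'|\leq C(1+|s|)^Cg'$. For a slow family put
\[
U_N=g(d)+|A|^2g_2(d)+\tr A^3\,g_3(d),\qquad E=V-H-c_*\tr A^3 .
\]

\begin{lemma}[approximate solution]\label{lem_ansatz}
Let $N$ be slow of order $p$, and suppose that $\partial^jh=O^*(\e^p)$ for all $j\geq2$. Then
\begin{equation}\label{ansatz}
\cS[U_N]=-Eg'(d)+O^*(\e^{2p})E+O^*(\e^b)
\end{equation}
with $b=2p$. If $p=1$, and for some $q\in\{1,2,3\}$
\begin{equation}\label{Gq}
\partial^jh=O^*(\e^{\min(j-1,q)})\qquad\text{for all }j\geq2,
\end{equation}
then \eqref{ansatz} holds with $b=q+1$.
\end{lemma}

\begin{proof}
The gradients of the extensions of $|A|^2$ and $\tr A^3$ are orthogonal to $\nabla d$. Hence
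\begin{multline*}
\cS[U_N]=\big(g'+|A|^2g_2'+\tr A^3g_3'\big)(\partial_t-\Delta)d+|A|^2Lg_2+\tr A^3\,Lg_3\\
+g_2\,(\partial_t-\Delta)|A|^2+g_3\,(\partial_t-\Delta)\tr A^3+O^*(\e^{4p}).
\end{multline*}
By \eqref{heat_d} and the choice of $g_2,g_3$, the first line equals $-Eg'+O^*(\e^{2p})E+O^*(\e^{4p})$. The second line is $O^*(\e^{2p})$. Under \eqref{Gq}, derivatives of $|A|^2$ and $\tr A^3$ of order two are $O^*(\e^{q+1})$. Their derivatives of order one are $O^*(\e^q)$, and these enter the heat operator with coefficients $O^*(\e)$. So the second line is then $O^*(\e^{q+1})$.
\end{proof}

\subsection{Derivation of the law of motion}

\begin{theorem}[law of motion]\label{thm_law}
Let $u$ be a solution whose nodal sets are slow of order $p$, and suppose that $\sup_x|u-g(d)|\to0$ as $t\to-\infty$. Then the local graphs of $\Gamma$ are tame, and
\[
u=g(d)+O^*(\e^p),\qquad V-H=O^*(\e^{2p}).
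\]
If $p=1$, then $E=O^*(\e^4)$, and the local graphs satisfy
\begin{equation}\label{reg}
\|h\|_s=O^*(\e^{-1})\ \text{ for }s<5,\qquad\partial^jh=O^*(\e^{\min(j-1,4)})\ \text{ for }j\geq2 .
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{heat_d}, $\cS[g(d)]=O^*(\e^p)$. Lemma \ref{lem_mp} (one-sided maximum principle), applied to $\pm(u-g(d))$, gives $u=g(d)+O^*(\e^p)$. Thus, on unit parabolic balls around nodal points, $u$ differs from a planar profile by $O^*(\e^p)$, and the same holds for all derivatives. By the implicit function theorem, $\partial^jh=O^*(\e^p)$ for all $j\geq2$.

Where $|d|\geq3$ we have $(\partial_t-\Delta+1)(1-|u|)\leq0$ for $t\ll0$. The maximum principle on parabolic balls of size $\ell/4$ therefore yields
\begin{equation}\label{tail}
1-|u|=O(\e^\infty)\qquad\text{where }|d|\geq\ell/2 .
\end{equation}

\begin{claim}[projection]\label{claim_proj}
If \eqref{ansatz} holds for $N=\Gamma$, then $E=O^*(\e^b)$.
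\end{claim}

\begin{proof}[Proof of the claim]
The function $w=u-U_\Gamma$ is tame and vanishes on $\Gamma$. We know that $w,E=O^*(\e^a)$ for $a=p$. It suffices to show that $a$ can always be replaced by $a'=\min(a+p,b)$.

Fix a nodal point at time $t_1$, and write $\Gamma$ as a graph over its tangent plane. Use the coordinates $(y,s,t)$, where $y$ is the graph coordinate of the foot point and $s=d$. For $|y|,|s|,|t-t_1|\leq2\ell$, the coefficients of the heat operator differ from the Euclidean ones by $O^*(\e^p)$. By \eqref{tail}, we may cut off $w$ for $|s|\geq\ell$. Then \eqref{ansatz} gives, for all $s\in\R$,
\begin{equation}\label{eq_w}
(\partial_t-\Delta_y+L)w=E(y,t)\,g'(s)+G,\qquad\|G\|_{L^2(ds)}=O^*(\e^{a'}).
\end{equation}
Write $w=\eta(y,t)g'+\psi$ with $\int\psi g'\,ds=0$, and set $\Theta=\int\psi^2ds$. The spectral gap implies
\[
(\partial_t-\Delta_y+\mu)\Theta\leq\mu^{-1}\int G^2\,ds .
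\]
Comparing with exponentials, we see that the boundary values on $|y|=2\ell$ and $t=t_1-2\ell$ contribute only $O(\e^\infty)$ where $|y|,|t-t_1|\leq\ell$. So there $\Theta=O^*(\e^{2a'})$, and hence $\psi=O^*(\e^{a'})$. Since $w=0$ at $s=0$, we get $\eta=-\psi|_{s=0}/g'(0)=O^*(\e^{a'})$. Finally, testing \eqref{eq_w} with $g'$ gives
\[
E=(\partial_t-\Delta_y)\eta-\frac{\int Gg'\,ds}{\int(g')^2\,ds}=O^*(\e^{a'}).
\]
This proves the claim.
\end{proof}

Lemma \ref{lem_ansatz} (approximate solution) and the claim give $V-H=O^*(\e^{2p})$.

Now let $p=1$, and suppose that \eqref{Gq} holds for some $q\leq3$. We know this for $q=1$. By the claim, $E=O^*(\e^{q+1})$. Together with \eqref{Gq}, this shows that all derivatives of $V-H$ of positive order are $O^*(\e^{q+1})$.

Rescale a local graph parabolically by $r=\e^{\kappa-1}$. The rescaled function has bounded parabolic $C^2$ norm. It solves graphical mean curvature flow with the forcing term $r(V-H)$, which is bounded in $C^s$ for $s<q$. The interior Schauder estimates bound it in $C^{s+2}$. Since $\kappa$ is arbitrary,
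\[
\|h\|_s=O^*(\e^{-1})\qquad\text{for }s<q+2 .
\]
This gives $\partial^jh=O^*(\e^{j-1})$ for $2\leq j\leq q+1$. It also shows that on unit balls $h$ differs from a polynomial of parabolic degree $q+1$ by $O^*(\e^{q+1})$. By tameness, $\partial^jh=O^*(\e^{q+1})$ for $j\geq q+2$. So \eqref{Gq} holds with $q+1$ in place of $q$. Taking $q=1,2,3$ in turn proves the theorem.
\end{proof}

\section{Spectral uniqueness}\label{sec_spec}

In this section, we estimate the difference between two interfaces. We work in a class that contains both mean curvature flows and nodal sets.

\begin{definition}[admissible]
Let $c\in\{0,c_*\}$. A family $N$ is \emph{$c$-admissible} if it consists of the level sets of a smooth function $T$ of oval type, satisfies \eqref{reg}, and $V=H+c\tr A^3+O^*(\e^4)$.
\end{definition}

By Theorem \ref{known}(a) and Lemma \ref{lem_type} (oval type), compact ancient noncollapsed flows are $0$-admissible. Fix an admissible family $N$ and consider
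\[
\cJ=\partial_t-\Delta_N-|A|^2,\qquad\cP=\partial_t-\Delta_N-2\nabla\log V\cdot\nabla .
\]
Since $\partial_tH=\Delta_NV+|A|^2V$, we have
\begin{equation}\label{JV}
\cJ(V\phi)=V\cP\phi+\phi\,\cJ V,\qquad\cJ V=\partial_t(V-H)=O^*(\e^4).
\end{equation}
Thus $\cP$ is, up to a small error, the linearized operator acting on time shifts $\phi$. From \eqref{reg} and tameness we also get
\begin{equation}\label{norms}
\begin{gathered}
\|A\|_{5/2}+\|V\|_{5/2}=O^*(\e),\qquad\|1/V\|_{5/2}=O^*(\e^{-1}),\\
\|V-H\|_{1/2}=O^*(\e^3),\qquad\|\cJ V\|_{1/2}=O^*(\e^{7/2}).
\end{gathered}
\end{equation}
We identify the space-time track of $N$ with a subset of $\R^{n+1}$ via $t=T(x)$. Given a final time $t_1\ll0$, we put
\[
D_R=\{|x|\leq R,\ T(x)\leq t_1\}.
\]
For small $\delta>0$, we call $\{\rho\geq\delta R\}$ the \emph{cylindrical region} at scale $R$, and its complement the \emph{tip region}.

\subsection{Estimate in the tip region}

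\begin{lemma}[tip estimate]\label{lem_tip}
There is a constant $C$ such that for $t_1\ll0$ and $0<\delta<1$ the following holds. If $\phi$ is continuous on $D_{2R}$ and $\cP\phi\leq0$ in the viscosity sense, then
\[
\sup_{D_R}\phi\leq\sup_{D_{2R}\cap\{\rho\geq\delta R\}}\phi_++C\delta\sup_{D_{2R}}\phi_+ .
\]
\end{lemma}

\begin{proof}
Taking the function $\rho=1/V$ in \eqref{JV}, and using $|A|^2\geq H^2/n$ and $H=(1+o(1))V$, we find
\[
\cP\rho=-\frac{|A|^2}V-\frac{\cJ V}{V^2}\leq-\frac V{2n}.
\]
Let $x_0\in D_R$ with $\rho(x_0)<\delta R$, and let
\[
\Omega=\{|x-x_0|<R,\ \rho<\delta R,\ T\leq t_1\}.
\]
We have $(\partial_t-\Delta_N)|x-x_0|^2=2(V-H)\,\nn\cdot(x-x_0)-2n$. In $\Omega$ we have $RV\geq1$, so \eqref{bdgeo} gives $|\cP|x-x_0|^2|\leq CRV$. Therefore, for a large constant $C_1$,
\[
\chi=\frac{|x-x_0|^2}{R^2}+C_1\Big(\delta-\frac\rho R\Big)
\]
satisfies $\cP\chi\geq0$ and $\chi\geq0$ in $\Omega$. The parabolic boundary of $\Omega$ lies in $\{\rho=\delta R\}\cup\{|x-x_0|=R\}$, and $\chi\geq1$ on the second piece. By the maximum principle,
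\[
\phi\leq\sup_{D_{2R}\cap\{\rho\geq\delta R\}}\phi_++\chi\sup_{D_{2R}}\phi_+\qquad\text{in }\Omega .
\]
Since $\chi(x_0)\leq C_1\delta$, the lemma follows.
\end{proof}

\subsection{Estimate in the cylindrical region}
On the shrinking cylinder, $V$ depends only on time and $\cP$ is the heat operator. In the variables $y=|t|^{-1/2}x'$ and $\tau=-\log|t|$, the equation $\cP\phi=0$ reads
\begin{equation}\label{OU}
\partial_\tau\phi=\Delta_y\phi-\tfrac12y\cdot\nabla_y\phi+\tfrac1{2m}\Delta_{S^m}\phi .
\end{equation}
In the Gaussian $L^2$ space, the operator on the right has the constants as its kernel, and its next eigenvalue is $-1/2$. This gap survives on $N$.

\begin{proposition}[decay of oscillation]\label{prop_decay}
For each $\beta\in(0,1)$ there are $C$ and $t_*$ such that the following holds. If $t_2<t_1\leq t_*$ and $\cP\phi=0$ on $[t_2,t_1]$, then
\[
\osc_{N_{t_1}}\phi\leq C\big(R(t_1)\,|t_2|^{-1/2}\big)^\beta\osc_{N_{t_2}}\phi .
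\]
\end{proposition}

\begin{proof}
Since $|T|\leq C(1+|x|^2)$, there is $c_0>0$ such that $D_S\subset\{T\geq t_2\}$ for $S=c_0|t_2|^{1/2}$. Suppose that the assertion fails. Then for each $i$ there are $t_2<t_1\leq-i$ and a solution with
\[
\osc_{N_{t_2}}\phi=1,\qquad\osc_{N_{t_1}}\phi>i\,(R(t_1)/S)^\beta .
\]
By the maximum principle, $W(R):=\osc_{D_R}\phi\leq1$ for $R\leq S$, and $R(t_1)<S$. Choose $R_i\in[R(t_1),S]$ maximizing $W(R)/R^\beta$ up to a factor $2$. Then $R_i\to\infty$. Also $1\geq W(R_i)\geq\frac i2(R_i/S)^\beta$, so $R_i/S\to0$.

Subtract from $\phi$ one of its values on $D_{R_i}$ and divide by $W(R_i)$. The resulting solutions $\phi_i$ satisfy
\begin{equation}\label{growth}
\osc_{D_{R_i}}\phi_i=1,\qquad|\phi_i|\leq2\lambda^\beta\ \text{ on }D_{\lambda R_i}\ \text{ for }1\leq\lambda\leq S/R_i .
\end{equation}
Rescale by $R_i^{-1}$. Along a subsequence, $t_1/R_i^2\to t_\infty\in(-\infty,0]$. By (O1) and (O2), the rescaled arrival times converge in $C^1_{\rm loc}$ to $-|x''|^2/(2m)$. On compact subsets of $\{x''\neq0\}$, the rescaled metrics and speeds therefore converge uniformly to those of the cylinder, with bounded first derivatives. So the first order coefficients of $\cP$ converge weakly.

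By the interior $W^{2,1}_q$ estimates, which hold up to the final time, the $\phi_i$ subconverge there to a solution $\phi_\infty$ of the heat equation on the cylinder for $t<t_\infty$. By \eqref{growth}, its Gaussian norm is $O(e^{-\beta\tau/2})$ as $\tau\to-\infty$. Since $\beta<1$, the spectral gap in \eqref{OU} forces $\phi_\infty$ to be constant.

Hence, for each fixed $\delta$, we have $\phi_i-\phi_\infty\to0$ uniformly on $D_{2R_i}\cap\{\rho\geq\delta R_i\}$. Lemma \ref{lem_tip} (tip estimate), applied to $\pm(\phi_i-\phi_\infty)$, gives
\[
1=\osc_{D_{R_i}}\phi_i\leq o(1)+C\delta .
\]
For small $\delta$ this is a contradiction.
\end{proof}

\begin{corollary}[linear theory]\label{cor_lin}\leavevmode
\begin{enumerate}[(a)]
\item For $t_0\ll0$ there is a linear right inverse $\cG$ of $\cP$ on $(-\infty,t_0]$ with the following property. If $0<\beta<\frac12$ and $\|F\|_{1/2}\leq\e^{2-\beta}$, then $\|\cG F\|_{5/2}\leq C_\beta\,\e^{-2\beta}$, with $C_\beta$ independent of $t_0$.
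\item If $\phi=O(\e^{-\beta})$ and $\cP\phi=O(\e^{2+\delta})$, where $\beta<1$ and $\delta>0$, then $\phi$ converges uniformly to a constant as $t\to-\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\cP\phi=F$ and $t'<t$, then the maximum principle gives
\begin{equation}\label{range}
\min_{N_{t'}}\phi-\int_{t'}^t\sup|F|\ \leq\ \phi|_{N_t}\ \leq\ \max_{N_{t'}}\phi+\int_{t'}^t\sup|F| .
\end{equation}

(a) Let $\phi_j$ solve $\cP\phi_j=F$ with zero data at time $-j$. By Duhamel's formula and Proposition \ref{prop_decay} (decay of oscillation) with exponent $\frac12$,
\[
\osc_{N_t}\phi_j\leq C\int_{-\infty}^t\min\Big\{1,\big(R(t)|s|^{-1/2}\big)^{1/2}\Big\}\,|s|^{\beta/2-1}\,ds\leq CR(t)^\beta .
\]
Fix $p_0\in N_{t_0}$. By \eqref{range}, $|\phi_j-\phi_j(p_0)|\leq CR(t)^\beta+C\e^{-\beta}=O^*(\e^{-\beta})$. For $j'>j$, the difference $\phi_{j'}-\phi_j$ solves the homogeneous equation after time $-j$, with initial oscillation $O(R(-j)^\beta)$. By the same proposition, its oscillation at any fixed time tends to zero as $j\to\infty$. Hence $\cG F:=\lim(\phi_j-\phi_j(p_0))$ exists and is linear in $F$. The Schauder estimates and \eqref{norms} give $\|\cG F\|_{5/2}=O^*(\e^{-\beta})$.

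(b) Apply Duhamel's formula on $[t_2,t]$, and the proposition with an exponent in $(\beta,1)$. Letting $t_2\to-\infty$ gives $\osc_{N_t}\phi=O(\e^\delta)$. Together with \eqref{range}, this proves convergence.
\end{proof}

\subsection{Proof of the spectral uniqueness theorem}
If $\|w\|_{5/2}\leq\e^{-3/4}$, we denote the normal graph $\{x+w\nn\}$ over $N$ by $N^w$. At corresponding points,
\begin{equation}\label{graph}
(V-H)_{N^w}=(V-H)_N+\cJ w+\cQ(w).
\end{equation}
The remainder $\cQ$ is at least quadratic in $w$ and its derivatives of parabolic order at most two. Its coefficients involve $A$, $\nabla A$, $V$ and $\nabla V$. Scaling and \eqref{norms} give $\cQ(0)=0$ and
\begin{equation}\label{Q}
\|\cQ(w)-\cQ(\tilde w)\|_{1/2}\leq O^*(\e^3)\big(\|w\|_{5/2}+\|\tilde w\|_{5/2}\big)\|w-\tilde w\|_{5/2}.
\end{equation}
In the same way, $A_{N^w}-A_N=O^*(\e^2)\|w\|_{5/2}$.

\begin{theorem}[spectral uniqueness]\label{thm_spec}
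Let $N$ and $\tilde N$ be $c$-admissible for the same $c$, with arrival times $T$ and $\tilde T$. If the Hausdorff distance between $N_t$ and $\tilde N_t$ is $O(\e^\theta)$ for some $\theta>0$, then $T-\tilde T$ converges to a constant as $|x|\to\infty$.
\end{theorem}

\begin{proof}
We may assume that $\theta<1$. For $t\ll0$ we have $\tilde N=N^w$ with $w=O(\e^\theta)$. By \eqref{reg}, $\|w\|_s=O^*(\e^{-1})$ for $s<4$. Interpolation gives $\|w\|_{5/2}=O^*(\e^{-5/8})$.

By \eqref{graph} and \eqref{norms}, $\|\cJ w+\cQ(w)\|_{1/2}=O^*(\e^3)$. So if $\|w\|_{5/2}=O^*(\e^a)$, then the Schauder estimates and \eqref{Q} give
\[
\|w\|_{5/2}=O^*(\e^\theta+\e^{1+2a}).
\]
After three iterations, $\|w\|_{5/2}=O^*(\e^\theta)$.

It follows that $\tr A^3$ differs on the two families by $O^*(\e^{4+\theta})$. Since they are admissible for the same $c$, the resonant terms cancel, and
\[
\cJ w=-\cQ(w)+O^*(\e^4)=O^*(\e^{3+\theta}).
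\]
By \eqref{JV}, the time shift $\phi=w/V=O^*(\e^{\theta-1})$ satisfies $\cP\phi=O^*(\e^{2+\theta})$. By Corollary \ref{cor_lin} (linear theory), $\phi$ converges to a constant. Finally, (O1) gives $(T-\tilde T)(x+w\nn)=\phi+O(w^2)$. This proves the theorem.
\end{proof}

\section{From spectral uniqueness to classification}\label{sec_class}

In this section, we prove the main theorems and their corollaries.

\subsection{Solutions asymptotic to a given flow}
Throughout this subsection, $M$ is a compact ancient noncollapsed flow.

\begin{lemma}[ordering]\label{lem_order}
Let $u$ be a solution with slow nodal sets and $\sup_x|u-g(d)|\to0$. Let $\tilde u$ be a solution with $\sup_x|u-\tilde u|\to0$ as $t\to-\infty$. If $\tilde u\geq0$ on $\Gamma_t$ for $t\ll0$, then $u\leq\tilde u$ everywhere.
\end{lemma}

\begin{proof}
Lemma \ref{lem_mp} (one-sided maximum principle) with $K=0$ applies to $u-\tilde u$. It gives the inequality for $t\ll0$, and the comparison principle extends it to all times.
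\end{proof}

\begin{proposition}[regularity]\label{prop_reg}
If $u$ is asymptotic to $M$, then $u$ is an Allen--Cahn oval with the same cylinder as $M$, and $\Gamma$ is $c_*$-admissible. Moreover, $A_\Gamma-A_M=O^*(\e^{6/5})$ at corresponding points.
\end{proposition}

\begin{proof}
We may assume that $\theta<1$ in \eqref{asym}. The function $u-g(d_M)$ is tame. By the implicit function theorem, $\Gamma$ is a normal graph over $M$ of a tame function of size $O^*(\e^\theta)$. So $\Gamma$ is slow of order $\theta$, and $\sup_x|u-g(d_\Gamma)|\to0$.

Suppose that $\Gamma$ is slow of order $p<1$. By Theorem \ref{thm_law} (law of motion), $V-H=O^*(\e^{2p})$ on $\Gamma$. Let $v=h_\Gamma-h_M$ be the difference of local graphs over the same plane. Then $v=O^*(\e^\theta)$, and
\[
\partial_tv-a^{ij}(\nabla h_\Gamma)\,v_{ij}-B\cdot\nabla v=O^*(\e^{2p}).
\]
Here $a^{ij}$ are the coefficients of graphical mean curvature flow, and $B=O^*(\e)$ depends on $\nabla h_\Gamma$, $\nabla h_M$ and $\nabla^2h_M$. Since $v$ is tame, the coefficients are bounded in $C^s$ for $s<\theta$ after rescaling by $\e^{\kappa-1}$. The Schauder estimates, with $s$ and $\kappa$ arbitrarily small, give $\partial^2v=O^*(\e^{2p})$. So $\Gamma$ is slow of order $\min(2p,1)$. After finitely many steps it is slow of order $1$.

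Now Theorem \ref{thm_law} (law of motion) gives \eqref{reg} and $E=O^*(\e^4)$. Interpolating between $v=O(1)$ and $\|v\|_s=O^*(\e^{-1})$ for $s<5$ yields $\|v\|_4=O^*(\e^{-4/5})$. Hence $A$, $V$, $\nabla V$ and $\partial_tV$ on $\Gamma$ differ from their values on $M$ by $O^*(\e^{6/5})$, $O^*(\e^{6/5})$, $O^*(\e^{11/5})$ and $O^*(\e^{16/5})$, respectively. In particular, $V_\Gamma=(1+o(1))H_M>0$, and \eqref{bdgeo} holds on $\Gamma$. Thus the $\Gamma_t$ are level sets of a function satisfying (O1) and (O3). It differs from the arrival time of $M$ by $O^*(\e^{\theta-1})$, so it satisfies (O2) as well.

Finally, for $\delta>0$, Lemma \ref{lem_order} (ordering) gives $u(\cdot,t)\leq u(\cdot,t-\delta)$. So $\partial_tu\leq0$, and the strong maximum principle gives $\partial_tu<0$.
\end{proof}

\begin{proposition}[existence]\label{prop_exist}
There is a solution $u$ with $u=g(d_M)+O^*(\e)$.
\end{proposition}

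\begin{proof}
We first absorb the cubic term. On $M$, let $\phi=\cG(c_*\tr A^3/H)$ and $w=H\phi$. By Corollary \ref{cor_lin} (linear theory) with $\beta$ arbitrarily small, and the higher Schauder estimates, $\|w\|_s=O^*(\e)$ for all $s$. Since $\cJ H=0$, we have $\cJ w=c_*\tr A^3$. By \eqref{graph} and \eqref{Q}, the family $N=M^w$ satisfies $E=O^*(\e^5)$. It also satisfies \eqref{Gq} with $q=3$ and $V=(1+o(1))H_M$.

Put $U=U_N$. Lemma \ref{lem_ansatz} (approximate solution) and the bounds for $g_2,g_3$ give
\[
|U|\leq1,\qquad\cS[U]=O^*(\e^4),\qquad\partial_tU=-(1+o(1))Vg'(d)+O(\e^\infty).
\]
Consider
\[
U^\pm(x,t)=U(x,t\mp\e^{1/2})\pm\e^{15/4}.
\]
Then $U^-\leq U\leq U^+$ for $t\ll0$. Since $\frac d{dt}\e^{1/2}=\frac14\e^{5/2}$, we have
\[
\pm\cS[U^\pm]=\big(\tfrac14+o(1)\big)\e^{5/2}Vg'(d)-\e^{15/4}\big(f'(g(d))+o(1)\big)+O^*(\e^4),
\]
with $V$ and $d$ evaluated at the shifted time. Where $|d|\leq2$, the first term dominates, because $V\geq\e^{9/8}$ for $t\ll0$. Where $|d|\geq2$, we have $f'(g(d))\leq-1$, so the second term is positive and dominates the third. Hence $U^+$ is a supersolution and $U^-$ is a subsolution on some interval $(-\infty,t_0]$.

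Solve \eqref{AC} with initial data $U(\cdot,-j)$ at time $-j$, and pass to a subsequential limit $u$. Then $U^-\leq u\leq U^+$ for $t\leq t_0$, and $|u|<1$ by the strong maximum principle. Therefore $u=U+O^*(\e^{3/2})=g(d_M)+O^*(\e)$.
\end{proof}

\subsection{Matching an Allen--Cahn oval with a flow}

\begin{lemma}[single layer]\label{lem_layer}
If $u$ is an Allen--Cahn oval, then $u=g(d)+O^*(\e)$, and $\Gamma$ is $c_*$-admissible.
\end{lemma}

\begin{proof}
Since $\partial_tu<0$, the function $T_u$ is smooth near infinity. By Lemma \ref{lem_type} (oval type) and Theorem \ref{thm_law} (law of motion), it suffices to show that $\sup_x|u-g(d)|\to0$.

Choose $r_0$ such that the first Dirichlet eigenvalue of $B_{r_0}$ is $\frac12$, and let $\varphi$ be the eigenfunction with $\varphi(0)=1$. For $0<\delta\leq\frac12$ we have $\Delta(\delta\varphi)+f(\delta\varphi)>0$, whereas $\Delta u+f(u)<0$. Increasing $\delta$ from $0$ to $\frac12$ shows that
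\begin{equation}\label{half}
u\geq\tfrac12\qquad\text{where }d>r_0 .
\end{equation}
Let $u_\infty$ be a limit of translates of $u$ along points $(x_i,t_i)$ with $t_i\to-\infty$.

If $d(x_i,t_i)\to+\infty$, then $u_\infty\geq\frac12$ everywhere. Comparison with the ODE $\dot a=f(a)$ gives $u_\infty\equiv1$.

If $d(x_i,t_i)$ is bounded, the nodal sets converge to a static hyperplane $\{s=0\}$. On $\{s>0\}$, the function $u_\infty$ is nonnegative and monotone in time. Its limits as $t\to\pm\infty$ are stationary, vanish on $\{s=0\}$, and are nontrivial by \eqref{half}. The only bounded positive solution of $\Delta u+f(u)=0$ in a half-space with zero boundary values is $g(s)$ \cite{BCN}. Hence $u_\infty=g(s)$ on $\{s\geq0\}$. By unique continuation for the heat equation with bounded potential \cite{SS}, this holds everywhere.

Finally, suppose that $d(x_i,t_i)\to-\infty$. Given $r>0$, there are times $t_i'\in(T_u(x_i),t_i)$ with $d(x_i,t_i')=-r$. By monotonicity and the previous case, $u(x_i,t_i)\leq u(x_i,t_i')\to g(-r)$. Since $r$ is arbitrary, $u(x_i,t_i)\to-1$.
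\end{proof}

\begin{proposition}[matching]\label{prop_match}
For every admissible family $N$ there is a compact ancient noncollapsed mean curvature flow $M=N^w$ with $\|w\|_{5/2}=O^*(\e)$.
\end{proposition}

\begin{proof}
By \eqref{JV} and \eqref{graph}, the graph of $w=V\phi$ moves by mean curvature provided that
\[
\phi=\cG\,\mathcal F(\phi),\qquad\mathcal F(\phi):=-\frac1V\Big(V-H+\phi\,\cJ V+\cQ(V\phi)\Big).
\]
We work in the unit ball of the norm $\|\phi\|_X=\sup_{t\leq t_0}\e^{1/5}\|\phi\|_{5/2}$. There, \eqref{norms} and \eqref{Q} give
\[
\|\mathcal F(\phi)\|_{1/2}=O^*(\e^2),\qquad\|\mathcal F(\phi)-\mathcal F(\tilde\phi)\|_{1/2}\leq O^*(\e^{23/10})\,\|\phi-\tilde\phi\|_X .
\]
Apply Corollary \ref{cor_lin} (linear theory) with $\beta=1/20$. It shows that $\cG\mathcal F$ has norm and Lipschitz constant at most $C\e(t_0)^{1/10}$ on the unit ball. For $t_0\ll0$ it is therefore a contraction. Applying the corollary to the fixed point with $\beta$ arbitrarily small gives $\|\phi\|_{5/2}=O^*(1)$.

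Thus $M=N^w$ is a mean curvature flow on $(-\infty,t_0]$, smooth by parabolic regularity, with $H_M=(1+o(1))V$. In each ball $B(x,c\rho(x))$ centered on $N_t$, the hypersurface $N_t$ is a single graph with curvature at most $C/\rho(x)$. The same then holds for $M_t$. So $M$ is mean convex and noncollapsed for $t\ll0$. These properties are preserved forward in time \cite{And}, and $M$ extends smoothly until it becomes extinct \cite{HK}.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm_eu}]
Existence is Proposition \ref{prop_exist}. Let $u_1$ and $u_2$ be asymptotic to $M$. By Proposition \ref{prop_reg} (regularity), both are Allen--Cahn ovals with $c_*$-admissible nodal sets, and these lie at distance $O(\e^\theta)$ from each other for some $\theta>0$. By Theorem \ref{thm_spec} (spectral uniqueness), $T_{u_1}-T_{u_2}$ converges to a constant at infinity. Time translation preserves \eqref{asym} for $\theta<1$, so we may assume that this constant is zero.

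For every $\delta>0$, the function $u_2(\cdot,t-\delta)$ is then positive on the nodal set of $u_1(\cdot,t)$ for $t\ll0$. Lemma \ref{lem_order} (ordering) gives $u_1(\cdot,t)\leq u_2(\cdot,t-\delta)$ for all $t$. Letting $\delta\to0$ and exchanging the roles of the two solutions gives $u_1=u_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_class}]
Let $u$ be an Allen--Cahn oval. By Lemma \ref{lem_layer} (single layer) and Proposition \ref{prop_match} (matching), there is a compact ancient noncollapsed flow $M$ with $d_M=d_\Gamma+O^*(\e)$. Hence $u=g(d_M)+O^*(\e)$.

If $u$ is also asymptotic to $\tilde M$, then Theorem \ref{thm_spec} (spectral uniqueness) applies to $M$ and $\tilde M$ with $c=0$. After a time translation, their arrival times satisfy $T-\tilde T\to0$ at infinity. So for every $\delta>0$, $M_t$ lies between $\tilde M_{t-\delta}$ and $\tilde M_{t+\delta}$ for $t\ll0$. By the avoidance principle this persists, and hence $M=\tilde M$. Together with Theorem \ref{thm_eu} (existence and uniqueness), this gives the bijection.
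\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_moduli}]
The bijection commutes with rigid motions and preserves the cylinder. By Theorem \ref{known} (ancient ovals), the parameters are the eigenvalues of $Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_shape}]
Let $u$ be asymptotic to $M$, centered as in Theorem \ref{known}, and let $O$ be an orthogonal symmetry of $M$. By Theorem \ref{thm_eu} (existence and uniqueness), $u(Ox,t)=u(x,t+\delta)$ for some $\delta$. Evaluating at $x=0$ and using $\partial_tu<0$ gives $\delta=0$. This proves the symmetry.

For convexity we may assume that $k\geq1$. Let $\lambda_1$ be the smallest principal curvature of $M$. Since $(\partial_t-\Delta)A^i_j=|A|^2A^i_j$, the ratio $\lambda_1/H\geq0$ is a viscosity supersolution of $\cP\phi=0$. Let $x_0\in M_{t_1}$ with $t_1\ll0$, and put $R=|x_0|$. Fix $\delta$ with $C\delta\leq\frac12$ in Lemma \ref{lem_tip} (tip estimate).

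By Theorem \ref{known}(b), $\lambda_1/H\geq\sigma:=c/\log R$ on $D_{2R}\cap\{\rho\geq\delta R\}$. Applying the lemma to $\sigma-\lambda_1/H$ gives $\lambda_1/H\geq\sigma/2$ at $x_0$. Thus $\lambda_1\geq\e^{11/10}$ on $M_t$ for $t\ll0$. By Proposition \ref{prop_reg} (regularity), $A_\Gamma-A_M=O^*(\e^{6/5})$. Hence $\Gamma_t$ is strictly convex for $t\ll0$.
\end{proof}

\end{document}
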